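\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\fl}{\mathfrak l}
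\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\dimp}{\dim_{\mathrm P}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{Porosity of badly approximable matrices on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
For all $m,n$ and all weights, we find the exact dimension above which badly approximable $m\times n$ matrices are null on every smooth manifold. No curvature, non-degeneracy or Diophantine condition is imposed on the manifold. The threshold is an explicit integer $\kappa$ determined by the coincidences between partial sums of the weights. The proof establishes porosity in prescribed directions, using Ratner's theorem and a colouring argument for representations of anisotropic groups. The main conclusions are these:
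\begin{itemize}
\item On every sufficiently smooth manifold of dimension greater than $\kappa$, the $\varepsilon$-badly approximable matrices have packing codimension at least $c(\varepsilon)>0$, independently of the manifold. For small $\varepsilon$ they contain an affine subspace of dimension $\kappa$.
\item For equal weights, $C^1$ smoothness suffices and $\kappa=\frac{mn}{2}\bigl(1-\frac1{\gcd(m,n)}\bigr)$.
\item The set of badly approximable $m\times n$ matrices meets every rectifiable curve in length zero if and only if $m$ and $n$ are coprime.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

A set $E\subset\R^d$ is \textit{porous} if every small ball contains a ball of comparable radius that misses $E$. Such a set has less than full packing dimension. This gives no information about the intersection of $E$ with a submanifold, because the holes may all lie off the submanifold. For that purpose one needs holes in prescribed directions. Given a linear subspace $W$, say that $E$ is \textit{porous along $W$} if there is $\eta>0$ such that for all $y\in\R^d$ and $0<\rho\le1$,
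\begin{equation}\label{eq:along}
B(y+w,\eta\rho)\cap E=\emptyset\quad\text{for some $w\in W$ with $|w|\le\rho$}.
\end{equation}
Here and below $|\cdot|$ is the supremum norm and $B(y,\rho)$ is an open ball for that norm. A line in the plane, for instance, is porous along every direction except its own.

Our general result, Theorem~\ref{main}, finds such holes in sets of badly approximable matrices as soon as $\dim W$ passes a sharp threshold. We first describe the Diophantine problem that this solves.

Fix \textit{weights} $\br=(r_1,\dots,r_m)$ and $\bs=(s_1,\dots,s_n)$, that is, positive numbers with $\sum r_i=\sum s_j=1$. Write $\|\bx\|_{\br}=\max_i|x_i|^{1/r_i}$, and similarly for $\bs$. The set of \textit{$\varepsilon$-badly approximable matrices} is
\[
\Bad_{\br,\bs}(\varepsilon):=\left\{Y\in\R^{m\times n}:\ \|Y\bq+\bp\|_{\br}\,\|\bq\|_{\bs}\ge\varepsilon\ \text{ for all }\bp\in\Z^m,\ \bq\in\Z^n\setminus\{\mathbf 0\}\right\},
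\]
and $\Bad_{\br,\bs}$ is the union of these sets over $\varepsilon>0$. For \textit{equal weights}, $r_i=1/m$ and $s_j=1/n$, we write $\Bad_{m,n}(\varepsilon)$ and $\Bad_{m,n}$. The set $\Bad_{\br,\bs}$ has Lebesgue measure zero and full Hausdorff dimension \cite{Schmidt,KleinbockWeiss}. Recently Wu \cite{Wu} proved that it is hyperplane absolute winning.

For vectors, meaning $\min(m,n)=1$, the measure remains zero on submanifolds, even degenerate ones. For equal weights and $C^1$ manifolds this goes back to Baker \cite{Baker}. Beresnevich, Datta, Ghosh and Ward \cite{BDGW} treated arbitrary weights on $C^2$ manifolds, under a mild condition on the tangent planes. Koivusalo and Ward \cite{KoivusaloWard} then used porosity to show, for equal weights, that $\Bad_{m,1}(\varepsilon)$ has less than full packing dimension in every $C^2$ graph with bounded first and second derivatives.

For $m,n\ge2$ no such statement can hold for all manifolds. If $\alpha$ and $\beta$ are badly approximable numbers, then $\left(\begin{smallmatrix}\alpha&x\\0&\beta\end{smallmatrix}\right)\in\Bad_{2,2}$ for every $x$. There are also curved examples. Anisotropic Hermitian forms give whole circles of badly approximable complex numbers \cite{Hines}, and these are circles in $\Bad_{2,2}$. The positive results for matrices therefore place geometric conditions on the manifold. In particular, the equidistribution theorems of L.~Yang \cite{LYang}, Shah and L.~Yang \cite{ShahYang} and P.~Yang \cite{PYang} show that $\Bad_{m,n}$ is null on analytic curves that satisfy suitable non-degeneracy conditions.

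We show that above a certain dimension no geometric condition is needed, and we compute that dimension. Let $\Lambda$ be a finite multiset of non-zero real numbers with sum zero. Split it into parts $\Lambda_1,\dots,\Lambda_p$, each with sum zero, and let $m_a$ and $n_a$ be the numbers of positive and negative elements of $\Lambda_a$. Define
\begin{equation}\label{eq:kappa}
\kappa(\Lambda):=\max\sum_{1\le a<b\le p}m_an_b,
\end{equation}
where the maximum is over all such ordered splittings, including the one with $p=1$. Put
\[
\kappa:=\kappa(\{r_1,\dots,r_m,-s_1,\dots,-s_n\}),\qquad
\ell:=\left\lceil\frac{\max_{i,j}(r_i+s_j)}{\min_{i,j}(r_i+s_j)}\right\rceil .
\]

\begin{theorem}\label{thm:manifold}
Let $m,n\in\N$ and let $\br,\bs$ be any weights.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there is $c=c(\varepsilon,\br,\bs)>0$ such that every $C^\ell$ submanifold $\cM\subset\R^{m\times n}$ with $\dim\cM>\kappa$ satisfies
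\[
\dimp\left(\Bad_{\br,\bs}(\varepsilon)\cap\cM\right)\le\dim\cM-c .
\]
In particular, almost no point of $\cM$ belongs to $\Bad_{\br,\bs}$.
\item[(ii)] For some $\varepsilon>0$, the set $\Bad_{\br,\bs}(\varepsilon)$ contains an affine subspace of dimension $\kappa$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:zero}
We have $\kappa=0$ exactly when
\[
\sum_{i\in I}r_i\ne\sum_{j\in J}s_j
\]
for all non-empty proper subsets $I\subset\{1,\dots,m\}$ and $J\subset\{1,\dots,n\}$. This condition is therefore necessary and sufficient for $\Bad_{\br,\bs}$ to be null on every smooth manifold of positive dimension. It holds for all weights outside finitely many hyperplanes.
\end{remark}

\begin{remark}
The constant $c$ comes from a compactness argument, and we obtain no rate in $\varepsilon$. For vectors with equal weights, \cite{KoivusaloWard} gives the optimal power of $\varepsilon$, with a factor depending on the manifold. Theorem~\ref{thm:manifold} does not recover that rate.
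\end{remark}

We also record the following consequences.
\begin{enumerate}
\item A closed formula for the threshold when the weights are equal, and a criterion for $\Bad_{m,n}$ to be purely unrectifiable (Theorem~\ref{thm:equal}).
\item A dimension drop for weighted vectors on all $C^2$ manifolds (Corollary~\ref{cor:vectors}).
\item Small values of integer polynomials along arbitrary rectifiable curves in the upper half-plane (Corollary~\ref{cor:poly}).
\end{enumerate}

Section~\ref{sec:general} states the porosity theorem and collects the tools that we need. Section~\ref{sec:proof} proves it. Theorem~\ref{thm:manifold} and its consequences are deduced in Section~\ref{sec:applications}.

\section{Porosity and badly approximable matrices}\label{sec:general}

The weights determine dilations of $\R^{m\times n}$,
\[
D_tY:=\left(e^{\lambda_{ij}t}\,Y_{ij}\right)_{i,j},\qquad\lambda_{ij}:=r_i+s_j,\quad t\in\R .
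\]
Let $\lambda_{\min}$ and $\lambda_{\max}$ be the smallest and largest of the $\lambda_{ij}$. Call a linear subspace of $\R^{m\times n}$ \textit{graded} if every $D_t$ preserves it.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $\eta=\eta(\varepsilon,\br,\bs)\in(0,1]$ with the following property. Let $W\subset\R^{m\times n}$ be a graded subspace with $\dim W>\kappa$, let $Y\in\R^{m\times n}$ and let $t\ge0$. Then there is $w\in W$ with $|w|\le1$ such that
\[
\left(Y+D_{-t}B(w,\eta)\right)\cap\Bad_{\br,\bs}(\varepsilon)=\emptyset .
\]
\end{theorem}

\begin{remark}
For equal weights each $D_t$ is a scalar, so all subspaces are graded. The theorem then says that $\Bad_{m,n}(\varepsilon)$ satisfies \eqref{eq:along}, with a single $\eta$, for every $W$ of dimension greater than $\kappa$.
\end{remark}

The plan of deducing a packing dimension drop on manifolds from porosity is that of \cite{KoivusaloWard}, where the holes come from a Dirichlet-type theorem. Here they come from Ratner's theorem. The idea of magnifying a manifold until it becomes a unipotent orbit, and then applying Ratner's theory, is due to Shah \cite{Shah09} and also underlies \cite{LYang,ShahYang,PYang}. Those papers use non-degeneracy to exclude all intermediate homogeneous subspaces. Without non-degeneracy such subspaces do occur. Our task is to bound the dimension of $W$ when they are compact, and this is done in Proposition~\ref{prop:aniso}.

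\subsection{Packing dimension and porosity}

The packing dimension $\dimp$ is countably stable and does not increase under locally Lipschitz maps. If the $\rho$-neighbourhood of a bounded set $E\subset\R^k$ has volume $O(\rho^c)$ as $\rho\to0$, then $\dimp E\le k-c$. See \cite{Falconer} for these facts. We need the following anisotropic form of the classical volume estimate for porous sets; compare \cite{MartioVuorinen}.

\begin{lemma}\label{lem:porous}
Let $D_t=\diag(e^{\lambda_1t},\dots,e^{\lambda_kt})$ act on $\R^k$, with all $\lambda_i\in[\lambda_{\min},\lambda_{\max}]$. Let $0<\eta\le1$ and $E\subset\R^k$. Suppose that for each $x\in E$ and all sufficiently large $t$ there is $h$ with $|h|\le1$ such that $x+D_{-t}B(h,\eta)$ misses $E$. Then
\[
\dimp E\le k-\frac{\lambda_{\min}}{\lambda_{\max}}\cdot\frac{(\eta/14)^k}{\log(6/\eta)} .
\]
\end{lemma}

\begin{proof}
By countable stability we may assume that $E$ is bounded and that the hypothesis holds for all $t\ge t_0$, with $t_0\ge0$ independent of $x$. Put
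\[
E_t=E+D_{-t}B(0,3),\qquad\tau=\lambda_{\min}^{-1}\log(6/\eta),\qquad\theta=(\eta/14)^k .
\]
Fix $t\ge t_0$. Let $x_1,\dots,x_P$ be a maximal subset of $D_tE$ whose mutual distances are at least $4$. The balls $B(x_i,7)$ cover $D_tE_t$, so $\vol(D_tE_t)\le14^kP$.

For each $i$, some ball $B(x_i+h_i,\eta)$ with $|h_i|\le1$ misses $D_tE$. The balls $B(x_i+h_i,\eta/2)$ are disjoint, have volume $\eta^k$ and lie in $D_tE_t$. They miss $D_tE_{t+\tau}$, because this set is contained in $D_tE+B(0,\eta/2)$. Hence $\vol(E_{t+\tau})\le(1-\theta)\vol(E_t)$, and so $\vol(E_t)=O(e^{-\theta t/\tau})$. Since $E_t$ contains the $e^{-\lambda_{\max}t}$-neighbourhood of $E$, the lemma follows.
\end{proof}

\subsection{Lattices and unipotent orbits}

Let $N=m+n$, and let $X=\SL_N(\R)/\SL_N(\Z)$ be the space of unimodular lattices in $\R^N$. Put
\[
H=\diag(r_1,\dots,r_m,-s_1,\dots,-s_n),\qquad a_t=e^{tH},\qquad u(Y)=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix},
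\]
so that $a_tu(Y)a_{-t}=u(D_tY)$. We identify $\R^{m\times n}$ with the upper right block of $\mathfrak{sl}_N(\R)$.

Suppose that $Y\in\Bad_{\br,\bs}(\varepsilon)$ and $t\ge0$. Then every non-zero vector $(\bx,\by)$ of $a_tu(Y)\Z^N$ satisfies $\max(\|\bx\|_{\br},\|\by\|_{\bs})\ge\min(1,\sqrt\varepsilon)$. By Mahler's criterion there is a compact set $K_\varepsilon\subset X$ with
\begin{equation}\label{eq:dani}
a_tu(Y)\Z^N\in K_\varepsilon\qquad\text{for all $Y\in\Bad_{\br,\bs}(\varepsilon)$ and $t\ge0$}.
\end{equation}
This is one direction of Dani's correspondence \cite{Dani}.

A semisimple Lie algebra over $\Q$ is called \textit{anisotropic} if it has no non-zero nilpotent element. Its ideals and quotients are then anisotropic as well. A lattice $z\in X$ gives $\R^N$ the rational structure $\Q z$. We use the following known result.

\begin{theorem}\label{thm:ratner}
Let $U\subset\SL_N(\R)$ be a connected unipotent subgroup and let $z\in X$. Let $\mathbf L$ be the smallest algebraic subgroup of $\SL_N$ that contains $U$ and is defined over $\Q$ for the rational structure $\Q z$. Then the radical of $\mathbf L$ is unipotent, and $\overline{Uz}=\mathbf L(\R)^\circ z$. If $Uz$ is bounded, then the quotient of the rational Lie algebra of $\mathbf L$ by its radical is anisotropic.
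\end{theorem}

The homogeneity of $\overline{Uz}$ is Ratner's orbit closure theorem \cite{Ratner}, and its description in terms of $\mathbf L$ is \cite[Proposition~3.2]{Shah91}. The last assertion follows from the compactness criterion for arithmetic quotients \cite{BHC,MostowTamagawa}.

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Theorem~\ref{main} is a consequence of the following statement about bounded orbits.

\begin{theorem}\label{thm:bounded}
Let $W\subset\R^{m\times n}$ be a graded subspace. Suppose that $Z\subset X$ is non-empty, compact and invariant under every $a_t$, and that $u(W)Z$ is bounded. Then $\dim W\le\kappa$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{thm:bounded}]
Suppose that for each $j\in\N$ the conclusion fails with $\eta=1/j$, for some $W_j$, $Y_j$ and $t_j$. Put $x_j=a_{t_j}u(Y_j)\Z^N$, and note that
\[
a_\tau u(w')x_j=a_{\tau+t_j}u(Y_j+D_{-t_j}w')\Z^N .
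\]
By \eqref{eq:dani}, each $w\in W_j$ with $|w|\le1$ is within $1/j$ of a matrix $w'$ such that $a_\tau u(w')x_j\in K_\varepsilon$ for all $\tau\ge0$. The case $w=0$ shows that the sequence $(x_j)$ is bounded. Along a subsequence, $x_j\to x$ and $W_j\to W$, where $W$ is graded and $\dim W>\kappa$. In the limit,
\[
a_\tau u(w)x\in K_\varepsilon\qquad\text{for all $\tau\ge0$ and all $w\in W$ with $|w|\le1$}.
\]

Let $Z$ be the set of limit points of $a_\tau x$ as $\tau\to+\infty$. It is non-empty, compact and $a_t$-invariant. For any $w\in W$ we have $u(w)a_\tau x=a_\tau u(D_{-\tau}w)x\in K_\varepsilon$ once $\tau$ is large. Thus $u(W)Z\subset K_\varepsilon$, which contradicts Theorem~\ref{thm:bounded}.
\end{proof}

\subsection{Reduction to anisotropic Lie algebras}

Let $V=V_\Q\otimes\R$ be a finite-dimensional real vector space with a rational structure. Let $H$ be an invertible, diagonalisable endomorphism of $V$ with trace zero. It need not be rational. Write $V^+$ and $V^-$ for the sums of its eigenspaces with positive and with negative eigenvalues, and set
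\[
\fu(V):=\{T\in\End(V):\ TV\subset V^+,\ TV^+=0\}.
\]
Let $\kappa(V)$ be the number \eqref{eq:kappa} attached to the multiset of eigenvalues of $H$. For $V=\R^N$ and the matrix $H$ of Section~\ref{sec:general}, we have $\fu(V)=\R^{m\times n}$ and $\kappa(V)=\kappa$.

\begin{proposition}\label{prop:aniso}
Let $\fl\subset\End(V_\Q)$ be an anisotropic semisimple Lie algebra with $[H,\fl_\R]\subset\fl_\R$. Suppose that $0$ and $V$ are the only rational subspaces invariant under both $\fl$ and $H$. Then
\[
\dim\left(\fl_\R\cap\fu(V)\right)\le\kappa(V).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}, assuming Proposition~\ref{prop:aniso}]
For $z\in Z$, apply Theorem~\ref{thm:ratner} with $U=u(W)$. Let $\fl(z)\subset\mathfrak{sl}_N(\R)$ be the real Lie algebra of the resulting group. It contains $W$. Since $a_t$ normalises $U$,
\[
\fl(a_tz)=\Ad(a_t)\,\fl(z).
\]

We first find a point $z$ for which $H$ normalises $\fl(z)$. The argument is a standard use of recurrence, as in \cite{MargulisTomanov,Mozes}. If $z=g\Z^N$, then $g^{-1}\fl(z)g$ is the smallest algebra containing $g^{-1}Wg$ among the countably many real Lie algebras of $\Q$-subgroups of $\SL_N$. So $z\mapsto\fl(z)$ is a Borel map into a finite union of Grassmannians. The compact set $Z$ carries an $a_t$-invariant probability measure. By the Poincar\'e recurrence theorem, $\fl(z)$ is recurrent under $\Ad(a_t)$ for some $z\in Z$. The operators $\Ad(a_t)$ are diagonal with positive entries, so Pl\"ucker coordinates show that every orbit in a Grassmannian converges to a fixed point as $t\to+\infty$. A recurrent point is therefore fixed.

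Fix such a $z$, and give $V=\R^N$ the rational structure $\Q z$. Then $\fl(z)=\fl_\R$ for a rational Lie algebra $\fl$, and $[H,\fl_\R]\subset\fl_\R$. By Theorem~\ref{thm:ratner}, the radical $\fn$ of $\fl$ consists of nilpotent endomorphisms and $\fl/\fn$ is anisotropic. Choose a maximal chain
\[
0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_p=V
\]
of rational subspaces invariant under both $\fl$ and $H$, and put $Q_a=V_a/V_{a-1}$.

The covolume of $a_tz\cap V_a$ in $V_a$ is a constant multiple of $\exp(t\tr(H|V_a))$. The whole orbit $\{a_tz:t\in\R\}$ lies in $Z$, so by Minkowski's theorem this covolume is bounded away from zero. Hence $H$ has trace zero on every $V_a$, and so on every $Q_a$.

By Engel's theorem, the subspace of $Q_a$ annihilated by $\fn$ is non-zero. It is rational and invariant under $\fl$. It is also invariant under $H$, because $H$ normalises the radical $\fn_\R$. By maximality of the chain, it is all of $Q_a$. Thus $\fl$ acts on $Q_a$ through a quotient of $\fl/\fn$, and Proposition~\ref{prop:aniso} applies. It shows that the image of $W$ in $\fu(Q_a)$ has dimension at most $\kappa(Q_a)$.

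An element of $W$ that acts as zero on every $Q_a$ vanishes on $V^+$ and maps each $V_b^-$ into $V_{b-1}^+$. Maps with these properties form a space of dimension $\sum_{a<b}\dim Q_a^+\dim Q_b^-$. Therefore
\[
\dim W\le\sum_a\kappa(Q_a)+\sum_{a<b}\dim Q_a^+\,\dim Q_b^- .
\]
Now list optimal splittings of the eigenvalues on $Q_1,\dots,Q_p$ one after another. This gives a splitting of the eigenvalues on $V$ for which the sum in \eqref{eq:kappa} equals the right-hand side above. Hence $\dim W\le\kappa$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:aniso}}

For the rest of this section, ``weight'' has its meaning from representation theory. We refer to \cite{Bourbaki} for facts about root systems and minuscule representations. Write $\fu=\fu(V)$. We may assume that $\fl_\R\cap\fu\ne0$.

\smallskip
\noindent\textit{Step 1: choosing a simple ideal.}
Derivations of $\fl_\R$ are inner, so some semisimple element $H_0\in\fl_\R$ has the same adjoint action on $\fl_\R$ as $H$. Take a Cartan subalgebra of $\fl_\CC$ containing $H_0$. It commutes with $H$, so it normalises $\fu_\CC$. As $\fu_\CC$ consists of nilpotent maps, $\fl_\CC\cap\fu_\CC$ is a sum of root spaces. Choose a $\Q$-simple ideal $\fs$ of $\fl$ such that $\fs_\CC$ contains one of these root spaces. Let $\ft$ be the part of the Cartan subalgebra that lies in $\fs_\CC$. Then
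\[
H=H_1+H_2,\qquad H_1\in\ft\cap\fs_\R,\qquad[H_2,\fs_\R]=0 .
\]
The map $H_2$ is diagonalisable over $\CC$, being the difference of two commuting diagonalisable maps.

The isotypic components of the $\fs$-module $V_\Q$ are invariant under $\fl$, and their real spans are invariant under $H_1$ and $H_2$. By hypothesis there is only one such component. It follows that
\[
V_\CC=\bigoplus_{\sigma\in\Sigma}E_\sigma\otimes R_\sigma,
\]
where the $E_\sigma$ are pairwise non-isomorphic, non-trivial, irreducible $\fs_\CC$-modules that form one Galois orbit. They have a common dimension $d$, and the multiplicity spaces $R_\sigma$ have a common dimension $\rho$. More precisely, the Galois group acts by automorphisms of the Dynkin diagram of $\fs_\CC$. This action is transitive on the simple factors and on the highest weights of the $E_\sigma$; see \cite{Tits}. We refer to this as \textit{Galois symmetry}.

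\smallskip
\noindent\textit{Step 2: an eigenbasis.}
In each $E_\sigma$ choose a basis of weight vectors $e$, with weights $\nu_e$. In each $R_\sigma$ choose a basis of eigenvectors $f$ of $H_2$, with eigenvalues $\mu_f$. The vectors $e\otimes f$ form a basis $\cB$ of $V_\CC$, and $H$ has eigenvalue $\nu_e(H_1)+\mu_f$ on $e\otimes f$. Since $H$ and $H_1$ have trace zero,
\begin{equation}\label{eq:mu}
\sum_{\sigma}\ \sum_{f\in R_\sigma}\mu_f=0,
\end{equation}
where $f$ runs over the chosen bases. Split $\cB=\cB^+\cup\cB^-$ according to the sign of the eigenvalue. The \textit{fibre} of $f$ is the set of the $d$ basis vectors of the form $e\otimes f$.

The other ideals of $\fl$ commute with $\fs$, so
\[
\fl_\CC\subset\fm:=\fs_\CC\oplus\bigoplus_\sigma\mathfrak{gl}(R_\sigma).
\]
The reductive algebra $\fm$ has a Cartan subalgebra that is diagonal in the basis $\cB$. As in Step 1, $\fm\cap\fu_\CC$ is a sum of root spaces. Let $\Phi$ be the set of roots of $\fs_\CC$ whose root spaces lie in $\fu_\CC$. It is non-empty by the choice of $\fs$. Let $\Psi$ be the set of ordered pairs $(f,f')$ of distinct basis vectors of a single $R_\sigma$ for which the elementary map $f\mapsto f'$, viewed in $\fm$, lies in $\fu_\CC$. Then
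\begin{equation}\label{eq:roots}
\dim(\fl_\R\cap\fu)\le\#\Phi+\#\Psi .
\end{equation}

If $(f,f')\in\Psi$, then the fibre of $f$ lies in $\cB^-$ and the fibre of $f'$ lies in $\cB^+$. Indeed, the elementary map kills no vector of the first fibre, and its image contains the second.

If $\alpha\in\Phi$, then a root vector $X_\alpha$ satisfies $X_\alpha^2=0$ on $V_\CC$. So $V_\CC$ is a sum of one- and two-dimensional modules for the copy of $\mathfrak{sl}_2$ attached to $\alpha$. In particular,
\begin{equation}\label{eq:pairing}
\langle\nu,\alpha^\vee\rangle\in\{-1,0,1\}\qquad\text{for every weight $\nu$ of $V_\CC$}.
\end{equation}
A basis vector with pairing $-1$ is not killed by $X_\alpha$, so it lies in $\cB^-$. One with pairing $1$ is in the image of $X_\alpha$, so it lies in $\cB^+$. For any root $\alpha$, call a pair $(e\otimes f,\,e'\otimes f)$ in a single fibre an \textit{$\alpha$-edge} if $\nu_{e'}-\nu_e=\alpha$. We have shown that when $\alpha\in\Phi$, every $\alpha$-edge belongs to $\cB^-\times\cB^+$.

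\smallskip
\noindent\textit{Step 3: counting pairs.}
Call a colouring of $\cB$ \textit{balanced} if the eigenvalues of $H$ add up to zero on each colour class. Call a pair of basis vectors \textit{mixed} if the two vectors have different colours. Applying \eqref{eq:kappa} to one ordering of the colours and to its reverse, we see that
\begin{equation}\label{eq:mixed}
\text{a balanced colouring has at most $2\kappa(V)$ mixed pairs in $\cB^-\times\cB^+$.}
\end{equation}
We prove the following lemma in \S\ref{sec:colour}.

\begin{lemma}\label{lem:colour}
There is a probability distribution on the balanced colourings without monochromatic fibres such that, for each $\alpha\in\Phi$, the expected number of mixed $\alpha$-edges is at least $2$.
\end{lemma}

Take a random colouring as in the lemma. For $(f,f')\in\Psi$, each vector in the fibre of $f$ forms a mixed pair with some vector in the fibre of $f'$. This gives at least $d\ge2$ mixed pairs in $\cB^-\times\cB^+$. These pairs determine $(f,f')$. They are not edges, because their two vectors lie in different fibres. An edge, in turn, determines its root. So the expected number of mixed pairs in $\cB^-\times\cB^+$ is at least $2\#\Phi+2\#\Psi$. Comparing this with \eqref{eq:mixed} and \eqref{eq:roots} proves Proposition~\ref{prop:aniso}. \qed

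\subsection{Proof of Lemma~\ref{lem:colour}}\label{sec:colour}

There are four cases. Anisotropy is used only in the first, and randomness only in the last.

\smallskip
\noindent\textit{Case 1: $\fs_\CC=\bigoplus_\sigma\mathfrak{sl}(E_\sigma)$, or $\fs_\CC=\bigoplus_\sigma\mathfrak{sp}(E_\sigma)$ for some symplectic forms on the $E_\sigma$.}

Let $\cA\subset\End(V_\Q)$ be the associative algebra generated by $\fs$. Then $\cA_\CC=\bigoplus_\sigma\End(E_\sigma)$, and $\cA$ is simple because $V_\Q$ is isotypic. So $\cA=M_{d/\delta}(\cD)$, where $\cD$ is a division algebra of degree $\delta$ over its centre $F$. The module $V_\Q$ has dimension $d\rho$ over $F$, and it is a sum of copies of $\cD^{d/\delta}$, each of dimension $d\delta$. Hence $\delta$ divides $\rho$.

In the special linear case $\fs=[\cA,\cA]$. This contains a non-zero nilpotent matrix unless $\delta=d$. So $d$ divides $\rho$. For each $\sigma$, number the bases as $e_1,\dots,e_d$ and $f_1,\dots,f_\rho$, and give $e_i\otimes f_j$ the colour $i-j\bmod d$. For each $\sigma$, a colour class uses every $f_j$ once and every $e_i$ exactly $\rho/d$ times. The weights of $E_\sigma$ add up to zero, so \eqref{eq:mu} shows that the colouring is balanced.

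In the symplectic case, the adjoint involution of $\cA_\CC$ is the unique anti-automorphism that equals $-1$ on $\fs$. It is therefore defined over $\Q$. It fixes $F$ pointwise, and its $(-1)$-eigenspace in $\cA$ is $\fs$. Thus $\cA$ has order at most $2$ in the Brauer group of $F$, and $\delta$ is a power of $2$. If $\delta=1$, then $\fs=\mathfrak{sp}_d(F)$, which is not anisotropic. So $\rho$ is even. Label the basis of each $E_\sigma$ as $e_{i,b}$, with $1\le i\le d/2$ and $b\in\{0,1\}$, so that $e_{i,0}$ and $e_{i,1}$ have opposite weights. Give $e_{i,b}\otimes f_j$ the colour $(i,\,b+j\bmod2)$. For each $\sigma$, a colour class uses every $f_j$ once and uses $e_{i,0}$ and $e_{i,1}$ equally often. So this colouring is also balanced.

In both colourings the vectors of a fibre have distinct colours. Every edge is therefore mixed, and each root has $\rho\ge2$ edges.

\smallskip
From now on assume that Case 1 does not hold. The colour of $e\otimes f$ will depend only on $e$, and we shall arrange that
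\begin{itemize}
\item[($*$)] each colour is used the same number of times in every $E_\sigma$, and the weights of all the vectors $e$ of that colour add up to zero.
\end{itemize}
Such a colouring is balanced by \eqref{eq:mu}. Every colour appears in every fibre, so no fibre is monochromatic once there is a mixed edge. Since $\Phi\ne\emptyset$, it only remains to count mixed edges. Duality commutes with the Galois action, so the next three cases cover all possibilities.

\smallskip
\noindent\textit{Case 2: each $E_\sigma$ is dual to some $E_{\bar\sigma}$ with $\bar\sigma\ne\sigma$.}

Number the bases so that the $i$th vectors of $E_\sigma$ and $E_{\bar\sigma}$ have opposite weights, and give every $i$th vector the colour $i$. Then ($*$) holds and every edge is mixed. Each root has an edge in some $E_\sigma$ and another in $E_{\bar\sigma}$.

\smallskip
\noindent\textit{Case 3: each $E_\sigma$ is self-dual.}

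In each $E_\sigma$, group the basis vectors of non-zero weight into pairs with opposite weights. Use one colour for each pair, and one for each basis vector of weight zero. By Galois symmetry we can use the same colours for all $\sigma$ in such a way that ($*$) holds.

Let $\alpha\in\Phi$. Suppose that some $E_\sigma$ has a weight $\nu\ne-\alpha/2$ with $\langle\nu,\alpha^\vee\rangle=-1$. Then it has $\alpha$-edges with weights $(\nu,\nu+\alpha)$ and $(-\nu-\alpha,-\nu)$. These two edges are distinct. Both are mixed, since their endpoints do not have opposite weights.

Suppose that there is no such weight. Consider any $E_\sigma$ on which the simple factor containing $\alpha$ acts non-trivially. By \eqref{eq:pairing}, its only weights not orthogonal to $\alpha$ are $\pm\alpha/2$. So the other simple factors act trivially on $E_\sigma$. A root is twice a weight only if it is a long root in type $C_l$ with $l\ge1$, so we may write $\alpha=2\epsilon_1$ in the usual coordinates. By invariance under the Weyl group, every non-zero weight of $E_\sigma$ is one of the $\pm\epsilon_i$. Hence $E_\sigma$ is the standard representation of this symplectic factor. The $E_\sigma$ are pairwise non-isomorphic, so the factor acts non-trivially on only one of them. Galois symmetry now puts us in Case 1, a contradiction.

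\smallskip
\noindent\textit{Case 4: no $E_\sigma$ has its dual among the constituents of $V_\CC$.}

Here $-1$ is not in the Weyl group. So the simple factors, which all have the same type, are of type $A_l$ with $l\ge2$, of type $D_l$ with $l\ge5$ odd, or of type $E_6$. In these types the Weyl group of a factor is transitive on its roots. Together with Galois symmetry, this shows that \eqref{eq:pairing} holds for every root of $\fs_\CC$. Thus each $E_\sigma$ is a tensor product of minuscule representations of distinct factors, and its weights have multiplicity one.

Let $\gamma$ be an element of the Weyl group of $\fs_\CC$ that fixes no non-zero vector. Colour the weights of one $E_\sigma$ by their $\gamma$-orbits, and transport the colouring to the other $E_\sigma$ by Galois symmetry. Each orbit has sum zero, so ($*$) holds. We now choose $\gamma$.

First suppose that the $E_\sigma$ have at least two non-trivial tensor factors. Let $\gamma$ be a Coxeter element, of order $h\ge3$. The transported colourings are also given by orbits of Coxeter elements, so it suffices to argue in one $E_\sigma$. Write $E_\sigma=E'\otimes E''$ with both factors non-trivial, where $E'$ is a representation of the simple factor containing $\alpha$. On each simple factor, $\gamma$ has a primitive $h$th root of unity as an eigenvalue. The weights of $E''$ span the weight space of every factor that acts non-trivially on $E''$. So some weight of $E''$ has a $\gamma$-orbit of length $h$. Fix weights $\nu'$ and $\nu'+\alpha$ of $E'$. For each $\nu''$ in that orbit, the edge with weights $(\nu'+\nu'',\,\nu'+\alpha+\nu'')$ is mixed, because a power of $\gamma$ that fixes $\nu''$ is the identity. This gives $h\ge3$ mixed $\alpha$-edges.

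Now suppose that each $E_\sigma$ is a minuscule representation of a single factor. If it were the standard representation of $\mathfrak{sl}_d$ or its dual, then each factor would act non-trivially on only one $E_\sigma$, since duals do not occur. That is Case 1. The table lists, up to duality, the other minuscule representations that are not self-dual. Call two weights \textit{neighbours} if they differ by a root. In the table, $\beta$ is the number of ordered pairs of weights whose difference is a given root, and $\Delta$ is the number of neighbours of a given weight.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c|c|c}
\text{representation}&\beta&\Delta&\Delta_0\\ \hline
\bigwedge^j\CC^h\text{ of }\mathfrak{sl}_h,\quad2\le j<h/2&\binom{h-2}{j-1}&j(h-j)&j\\
\text{half-spin of }D_l,\quad l\ge5\text{ odd}&2^{l-3}&\binom l2&3\\
\text{$27$-dimensional of }E_6&6&16&2
\end{array}
\]
In each row there is an element of the Weyl group, fixing no non-zero vector, such that every weight has at most $\Delta_0$ neighbours in its own orbit.
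\begin{itemize}
\item For $\mathfrak{sl}_h$ take an $h$-cycle. The weights correspond to the $j$-element subsets $S\subset\Z/h\Z$, and neighbours share $j-1$ elements. Since $\sum_{t\ne0}\#(S\cap(S+t))=j(j-1)$, at most $j$ translates of $S$ are neighbours of $S$.
\item For $D_l$ take $(x_1,\dots,x_l)\mapsto(-x_1,\dots,-x_{l-2},-x_l,x_{l-1})$, which has order $4$.
\item For $E_6$ take a Coxeter element of a subsystem $A_2\times A_2\times A_2$, which has order $3$.
\end{itemize}
Use this element on every simple factor, and let $\gamma$ be a uniformly random conjugate of the product. For every choice of $\gamma$, a proportion at least $1-\Delta_0/\Delta$ of the edges in each fibre are mixed. The distribution of the partition of a fibre into colours is invariant under the Weyl group, which is transitive on the roots of the relevant factor. So the expected number of mixed $\alpha$-edges is at least $\beta(1-\Delta_0/\Delta)$. In the three rows this is at least
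\[
3\cdot\tfrac23,\qquad4\cdot\tfrac7{10},\qquad6\cdot\tfrac78,
\]
where for the first row we used $h\ge5$ and $h-j\ge3$. Each of these numbers is at least $2$. This proves Lemma~\ref{lem:colour}, and with it Theorem~\ref{main}. \qed

\section{Applications}\label{sec:applications}

\subsection{Badly approximable matrices on manifolds}

When the weights are unequal, the tangent spaces of a manifold need not be graded. We show that, outside a set of lower dimension, the dilations $D_t$ still magnify the manifold to a graded subspace of the same dimension.

\subsubsection{Proof of Theorem~\ref{thm:manifold}(i)}

Let $k=\dim\cM>\kappa$, and let $\eta$ be given by Theorem~\ref{main}. We write $\omega=(i,j)$ for a matrix position and $\lambda_\omega=\lambda_{ij}$.

Fix $Y\in\cM$. The Pl\"ucker coordinates of the tangent space at $Y$ are indexed by sets $S$ of $k$ positions. Among the sets with non-zero coordinate, keep those that maximise $\sum_{\omega\in S}\lambda_\omega$. Among these, choose one whose coordinate has the largest modulus. Near $Y$, the manifold is a $C^\ell$ graph
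\[
\phi(x)=\bigl(x,(f_\omega(x))_{\omega\notin S}\bigr),
\]
with $x$ in an open subset of $\R^S$. Replacing $\omega'\in S$ by $\omega\notin S$ multiplies the Pl\"ucker coordinate by $\pm\partial_{\omega'}f_\omega$. So, at the point $x$ with $\phi(x)=Y$,
\begin{equation}\label{eq:adapted}
\partial_{\omega'}f_\omega(x)=0\ \text{ if }\lambda_{\omega'}<\lambda_\omega,\qquad
|\partial_{\omega'}f_\omega(x)|\le1\ \text{ if }\lambda_{\omega'}=\lambda_\omega .
\end{equation}
For each $S$, countably many such graphs cover the part of $\cM$ where the coordinate indexed by $S$ is non-zero. It is therefore enough to fix one graph and bound the packing dimension of the set of $x$ that satisfy \eqref{eq:adapted} and $\phi(x)\in\Bad_{\br,\bs}(\varepsilon)$.

Call such a point \textit{flat} if, whenever $\lambda_{\omega'}<\lambda_\omega$, all derivatives of $\partial_{\omega'}f_\omega$ of order at most $\ell-1$ vanish there. Suppose that $x$ is not flat, and consider a non-vanishing derivative of least order. By \eqref{eq:adapted} this order is positive. So some derivative $g$ of some $\partial_{\omega'}f_\omega$, of order at most $\ell-2$, satisfies $g(x)=0$ and $\nabla g(x)\ne0$. The points that are not flat therefore lie on finitely many $C^1$ hypersurfaces, and they form a set of packing dimension at most $k-1$.

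Let $E$ be the set of flat points, and let $x\in E$. The Taylor polynomial of $f_\omega$ at $x$ of degree $\ell$ involves only variables with $\lambda_{\omega'}\ge\lambda_\omega$. For bounded $h\in\R^S$, the Taylor remainder at $x+D_{-t}h$ is $o(e^{-\ell\lambda_{\min}t})$, and $\ell\lambda_{\min}\ge\lambda_\omega$. Hence
\begin{equation}\label{eq:blowup}
D_t\bigl(\phi(x+D_{-t}h)-\phi(x)\bigr)\longrightarrow L_xh\qquad\text{as $t\to+\infty$},
\end{equation}
uniformly for $|h|\le2$. Here $L_x$ is the linear map given by
\[
(L_xh)_\omega=h_\omega\quad(\omega\in S),\qquad
(L_xh)_\omega=\sum_{\omega'\in S,\ \lambda_{\omega'}=\lambda_\omega}\partial_{\omega'}f_\omega(x)\,h_{\omega'}\quad(\omega\notin S).
\]
This map commutes with the dilations, so its image $W$ is a graded subspace of dimension $k$. By \eqref{eq:adapted}, $|h|\le|L_xh|\le mn|h|$.

Take $t$ so large that the error in \eqref{eq:blowup} is less than $\eta/2$. Theorem~\ref{main} provides $w=L_xh$, with $|h|\le|w|\le1$, such that $\phi(x)+D_{-t}B(w,\eta)$ misses $\Bad_{\br,\bs}(\varepsilon)$. Put $\eta'=\eta/(2mn)$. Then
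\[
\phi\bigl(x+D_{-t}B(h,\eta')\bigr)\subset\phi(x)+D_{-t}B(w,\eta),
\]
so $x+D_{-t}B(h,\eta')$ misses $E$. Lemma~\ref{lem:porous} now gives $\dimp E\le k-c$, where
\[
c=\frac{\lambda_{\min}}{\lambda_{\max}}\cdot\frac{(\eta'/14)^{mn}}{\log(6/\eta')}\in(0,1).
\]
This constant does not depend on $\cM$, and the dimension bound follows. Taking the union over $\varepsilon=1,\frac12,\frac13,\dots$ shows that $\Bad_{\br,\bs}$ is null in $\cM$. \qed

\subsubsection{Proof of Theorem~\ref{thm:manifold}(ii)}

We extend the elementary triangular example from the introduction. A splitting that attains the maximum in \eqref{eq:kappa} partitions the rows into sets $I_1,\dots,I_p$ and the columns into sets $J_1,\dots,J_p$, with
\[
\theta_a:=\sum_{i\in I_a}r_i=\sum_{j\in J_a}s_j .
\]
By \cite{KleinbockWeiss}, there is an $I_a\times J_a$ matrix $B_a$ that is badly approximable for the weights $(r_i/\theta_a)_{i\in I_a}$ and $(s_j/\theta_a)_{j\in J_a}$. Dividing the weights by $\theta_a$ raises both quasi-norms to the power $\theta_a$. So there is $\varepsilon>0$ such that, for every $a$,
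\[
\|B_a\bq_a+\bp_a\|_{\br}\,\|\bq_a\|_{\bs}\ge\varepsilon\qquad\text{for all }\bp_a\in\Z^{I_a},\ \bq_a\in\Z^{J_a}\setminus\{\mathbf 0\}.
\]

Consider the matrices $Y$ whose $I_a\times J_b$ block is arbitrary for $a<b$, equal to $B_a$ for $a=b$, and zero for $a>b$. They form an affine subspace of dimension $\kappa$. Given integer vectors $\bp$ and $\bq\ne\mathbf 0$, let $a$ be the largest index for which the $J_a$-part $\bq_a$ of $\bq$ is non-zero. The $I_a$-part of $Y\bq+\bp$ is then $B_a\bq_a+\bp_a$. Hence $\|Y\bq+\bp\|_{\br}\|\bq\|_{\bs}\ge\varepsilon$, and $Y\in\Bad_{\br,\bs}(\varepsilon)$. \qed

\subsection{Equal weights and rectifiable sets}

A set is \textit{purely $k$-unrectifiable} if it meets every Lipschitz image of $\R^k$ in a set of $k$-dimensional Hausdorff measure $\cH^k$ zero. Coprimality of $m$ and $n$ already plays a role in the work of Shah and Yang \cite{ShahYang} on analytic curves in general position. The next theorem shows that it decides whether $\Bad_{m,n}$ is null on all curves.

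\begin{theorem}\label{thm:equal}
Let $1\le k\le mn$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\displaystyle k>\frac{mn}{2}\left(1-\frac1{\gcd(m,n)}\right)$.
\item[(b)] For each $\varepsilon>0$ there is $c>0$ such that $\dimp(\Bad_{m,n}(\varepsilon)\cap\cM)\le k-c$ for every $k$-dimensional $C^1$ submanifold $\cM$.
\item[(c)] $\Bad_{m,n}$ is purely $k$-unrectifiable.
\item[(d)] $\Bad_{m,n}$ contains no affine subspace of dimension $k$.
\end{enumerate}
In particular, $\Bad_{m,n}$ meets every rectifiable curve in length zero if and only if $\gcd(m,n)=1$.
\end{theorem}

\begin{remark}
For $m=n$ the threshold is $n(n-1)/2$. So no smooth family of badly approximable square matrices has more parameters than the triangular matrices with a fixed diagonal. For coprime $m$ and $n$, one may fix all but one of the entries arbitrarily, and almost no value of the remaining entry gives a badly approximable matrix.
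\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
For equal weights $\ell=1$. Put $g=\gcd(m,n)$. A part in \eqref{eq:kappa} has sum zero exactly when $m_a/m=n_a/n$, that is, when $(m_a,n_a)=g_a(m/g,n/g)$ for some $g_a\in\N$. Since $\sum_ag_a=g$,
\[
\sum_{a<b}m_an_b=\frac{mn}{2g^2}\Bigl(g^2-\sum_ag_a^2\Bigr).
\]
This is largest when every $g_a$ equals $1$, which gives $\kappa=\frac{mn}2(1-1/g)$. So Theorem~\ref{thm:manifold} shows that (a) implies (b) and that (d) implies (a). Up to an $\cH^k$-null set, a Lipschitz image of $\R^k$ is covered by countably many $k$-dimensional $C^1$ submanifolds \cite[3.2.29]{Federer}. Thus (b) implies (c). Finally, (c) clearly implies (d).
\end{proof}

\subsection{Weighted badly approximable vectors}

For vectors, Theorem~\ref{thm:manifold} removes the condition on tangent planes from the result of \cite{BDGW} on real manifolds. It also extends the dimension drop of \cite{KoivusaloWard}, without its rate, to all weights.

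\begin{corollary}\label{cor:vectors}
Suppose that $\min(m,n)=1$. For all weights and every $\varepsilon>0$, there is $c>0$ such that $\dimp(\Bad_{\br,\bs}(\varepsilon)\cap\cM)\le\dim\cM-c$ for every $C^2$ submanifold $\cM$ of positive dimension.
\end{corollary}

\begin{proof}
By Remark~\ref{rem:zero}, $\kappa=0$. Every $\lambda_{ij}$ lies in $(1,2]$, so $\ell\le2$.
\end{proof}

\subsection{Integer polynomials on curves in the complex plane}

Let $d\ge2$, and write $|P|$ for the largest modulus of a coefficient of a polynomial $P$. For non-real $z$, the pigeonhole principle gives infinitely many integer polynomials of degree at most $d$ with $|P(z)|\le C(z,d)\,|P|^{-(d-1)/2}$. Sprind\v{z}uk \cite{Sprindzuk} proved that the exponent cannot be increased for almost every $z\in\CC$. In even degree, the constant can be made arbitrarily small at almost every point of any rectifiable curve.

\begin{corollary}\label{cor:poly}
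Let $d\ge2$ be even. For $\cH^1$-almost every point $z$ of any rectifiable curve in the upper half-plane,
\[
\inf\left\{|P|^{(d-1)/2}\,|P(z)|:\ P\in\Z[T]\setminus\{0\},\ \deg P\le d\right\}=0 .
\]
\end{corollary}

\begin{proof}
Let $Y(z)$ be the real $2\times(d-1)$ matrix whose columns are the coordinates of $z^2,\dots,z^d$ in the basis $1,z$ of $\CC$. Its first column is $(-|z|^2,\,2\operatorname{Re}z)$, so $z\mapsto Y(z)$ is a smooth embedding of the upper half-plane. Since $\gcd(2,d-1)=1$, Theorem~\ref{thm:equal} shows that $Y(z)\notin\Bad_{2,d-1}$ for almost every $z$ on the curve.

For such a $z$ and any $0<\delta<1$, there are $\bp\in\Z^2$ and $\bq\in\Z^{d-1}\setminus\{\mathbf 0\}$ with $|Y(z)\bq+\bp|<\delta|\bq|^{-(d-1)/2}$. Let $P$ be the polynomial whose coefficients, in order of increasing degree, are $(\bp,\bq)$. Then $|P|\le C|\bq|$ and $|P(z)|\le C|Y(z)\bq+\bp|$, where $C$ depends only on $z$ and $d$. Letting $\delta\to0$ proves the claim.
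\end{proof}

\end{document}
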